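\documentclass[letterpaper]{scrartcl}

\usepackage{amssymb, amsthm, mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\ee}{\mathbb{E}\,}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\ent}{\operatorname{Ent}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\hs}{\mathrm{HS}}

\begin{document}
\title{\raggedright Critical Scaling at the Localization Transition in the Ultrametric Ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\minisec{Abstract}
We determine how the ultrametric ensemble approaches its Anderson transition at $c=0$, from both sides and at every coupling strength. In the insulator, the participation volume of the eigenfunctions diverges like $\exp(\Theta(1/c))$. In the metal, the typical local density of states vanishes like $\exp(-\Theta(1/|c|))$. The associated lengths diverge faster, and asymmetrically. The localization length is $c^{-2/c}$, around which the displacement of a particle obeys a Gumbel law. The metallic correlation length is $|c|^{-1/|c|}$, around which the local density of states obeys a log-normal law. Both laws are explicit, and they depend on the microscopic parameters only through the product of the coupling and the density of states.
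\bigskip

\section{Introduction}
The scaling theory of localization \cite{AALR} describes a metal-insulator transition through the quantities which diverge or vanish at it. The mathematical theory has concentrated on the existence of the two phases, most recently for the Anderson model itself \cite{OAI}, and much less is known about the approach to the critical point. A standard setting for this question is provided by power-law random band matrices (PRBM) \cite{MFDQS,EM}, whose entries decay like $|x-y|^{-\alpha}$. Field theory predicts a length of order $\exp(\mathrm{const}/|\alpha-1|)$ \cite{MFDQS}, while simulations suggest different divergences on the two sides of $\alpha=1$ \cite{CGO}. The rigorous bounds on localization lengths in \cite{FYY} concern fixed $\alpha$ and, near $\alpha=1$, bandwidths growing with the volume. Here we answer the question for the hierarchical version of the PRBM, the ultrametric ensemble of Fyodorov, Ossipov and Rodriguez \cite{FOR}, which also serves as a model of the many-body avalanche transition \cite{SHDV}.

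Let $B_n=\{1,\dots,2^n\}$, and let $d(x,y)$ be the least $r$ for which $x$ and $y$ belong to the same dyadic block of length $2^r$. Thus $B_R$ is the ball of radius $R$ about the site $1$. Let $\Phi_{n,r}$ be the direct sum, over the blocks of length $2^r$, of independent GOE matrices with off-diagonal variance $2^{-r}$ and diagonal variance $2^{1-r}$. Taking these independent for different $r$ and consistent in $n$, we set
\begin{equation}\label{Hdef}
H_n=\sum_{r=0}^n\sqrt{t_r}\,\Phi_{n,r},\qquad t_0=1,\qquad t_r=J^2\,2^{-(1+c)r}\quad(r\ge1).
\end{equation}
The coupling $J>0$ is arbitrary and fixed. The entries have variance of order $2^{-(2+c)d(x,y)}$, so $c$ corresponds to $2(\alpha-1)$.

Von Soosten and Warzel proved localization and Poisson statistics for $c>0$ \cite{vSW17,vSW18}, and delocalization and continuous spectrum for $-1<c<-1/2$ \cite{vSW19}. Their estimates are for fixed $c$, and no use is made of them below. We write $\nu_c$ for the infinite-volume density of states. Proposition~\ref{dos} shows that it is H\"older continuous and that $\nu_c\to\nu_0$ uniformly as $c\to0$, so it does not detect the transition.

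We start in the insulator. Denote the normalized eigenfunctions of $H_n$ by $\psi_\lambda$. The number of sites which a typical eigenfunction occupies is measured by the exponential of the mean entropy
\[
\mathcal{E}_n=-2^{-n}\,\ee\sum_{\lambda\in\sigma(H_n)}\sum_{x\in B_n}|\psi_\lambda(x)|^2\ln|\psi_\lambda(x)|^2 .
\]

\begin{theorem}[Participation volume]\label{volumethm}
There are $c_0>0$ and $C<\infty$ such that
\[
\frac{1}{Cc}\le\mathcal{E}_n\le\frac{C}{c}
\]
for all $0<c<c_0$ and $n\ge C/c$.
\end{theorem}

The occupied sites are spread over a much larger region. For a bounded Borel function $f$, let
\[
P_n(R,f)=\ee\sum_{\lambda\in\sigma(H_n)}f(\lambda)\,|\psi_\lambda(1)|^2\sum_{y\in B_R}|\psi_\lambda(y)|^2 .
\]
If $f$ is the indicator of a set, this is the infinite-time average of the probability that a particle started at the site $1$ has its energy in that set and is found within distance $R$.

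\begin{theorem}[Localization length]\label{gumbelthm}
Let $s\in\rr$ and $R=\lfloor \frac{2}{c\ln2}(\ln\frac1c+s)\rfloor$. Then, for every bounded Borel function $f$,
\[
\lim_{c\downarrow0}\limsup_{n\to\infty}\left|P_n(R,f)-\int f(E)\exp\left(-\frac{2}{\ln 2}\sqrt{\frac{2\pi}{3}}\,J\nu_0(E)\,e^{-s}\right)\nu_0(E)\,dE\right|=0 .
\]
\end{theorem}

Theorems~\ref{volumethm} and~\ref{gumbelthm} are proved in Section~\ref{insulator}.

In the metal we use the local density of states
\[
\rho_\eta(E)=\frac1\pi\lim_{n\to\infty}\im\langle\delta_1,(H_n-E-i\eta)^{-1}\delta_1\rangle .
\]
The limit exists almost surely by the resolvent identity, because $\sum_r\sqrt{t_r}<\infty$. It is the Poisson transform of the infinite-volume spectral measure of $\delta_1$. For almost every $E$, its boundary value is therefore the density of the absolutely continuous part of that measure. The mean of $\rho_\eta(E)$ tends to $\nu_c(E)$ in both phases, and it is the geometric mean which serves as an order parameter \cite{EM}.

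\begin{theorem}[Order parameter]\label{orderthm}
Suppose $\nu_0(E)>0$. There are $c_0>0$ and $C<\infty$ such that, for $-c_0<c<0$, the variables $\ln\rho_\eta(E)$ converge in $L^1$ as $\eta\downarrow0$ to a limit $\ln\rho(E)$, and
\[
\frac{1}{C|c|}\le-\ee\ln\rho(E)\le\frac{C}{|c|}.
\]
\end{theorem}

The last result identifies the energy resolution beyond which the spectral measure stops fluctuating. Near $c=0$, the resolution $\eta$ probes blocks of length $\eta^{-1+o(1)}$.

\begin{theorem}[Correlation length]\label{lognormalthm}
Suppose $\nu_0(E)>0$, let $s\in\rr$, and set $\eta=(|c|e^{-s})^{1/|c|}$. As $c\uparrow0$, the variable $\ln\left(\rho(E)/\rho_\eta(E)\right)$ converges in distribution to a Gaussian with mean $-\sigma^2/2$ and variance
\[
\sigma^2=\frac{e^{-s}}{2\pi^2\ln 2\,\left(J\nu_0(E)\right)^2}.
\]
\end{theorem}

Theorems~\ref{orderthm} and~\ref{lognormalthm} are proved in Section~\ref{metal}.

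All four statements are governed by the Thouless number $g_r=2^rt_r=J^22^{-cr}$. When $g_r$ is small, the $r$-th scale splits an eigenfunction with probability of order $\sqrt{g_r}$. When it is large, that scale multiplies the local density of states by a factor with variance of order $1/g_r$. Theorems~\ref{volumethm} and~\ref{orderthm} count the $\Theta(1/|c|)$ scales on which $g_r$ is of order one. They give the critical exponent one for the logarithm of the volume, in agreement with \cite{MFDQS}. The lengths are instead set by the scale at which the \emph{sum} of all remaining effects drops to order one, namely $\sqrt{g_r}\asymp c$ and $1/g_r\asymp|c|$. This produces $c^{-2/c}$ and $|c|^{-1/|c|}$.

The picture of pairwise resonances used in Section~\ref{insulator} is due to Levitov \cite{Lev}, and was developed in \cite{ME,FOR}. The use of characteristics in Section~\ref{metal} follows \cite{vSWRP,vSW19}. The difficulty in both sections is that $g_r$ is of order one on scales as large as $2^{1/|c|}$. Errors must therefore be bounded by powers of $g_r$ alone, and even one logarithm of the volume is too much to lose. Our proofs use the hierarchical structure and do not cover the PRBM. We also do not prove that $c\,\mathcal{E}_n$ or $c\,\ee\ln\rho(E)$ converges.

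\section{Regularity of the Density of States}\label{dossection}
Throughout, $|c|\le1/25$. Constants may depend on $J$, but not on $c$ or on the volume, and $\|\cdot\|_p$ is the norm of $L^p(\mathbb{P})$. For $m\ge1$ and $N=2^m$, let
\[
H_{m,\tau}=H_{m-1}\oplus H_{m-1}'+\Phi(\tau),\qquad 0\le\tau\le 2t_m .
\]
Here $H_{m-1}'$ is an independent copy of $H_{m-1}$, and $\Phi$ is an independent symmetric matrix Brownian motion such that $\Phi(1)$ has the law of $\Phi_{m,m}$. Thus $H_m=H_{m,t_m}$. We write $S=S_{m,\tau}(z)=N^{-1}\tr(H_{m,\tau}-z)^{-1}$, abbreviate $S_m=S_{m,t_m}$, and let $\nu_{m,\tau}$ be the density of the mean eigenvalue distribution. The noncommutative Khintchine inequality gives
\begin{equation}\label{moments}
\int|E|^p\,\nu_{m,\tau}(E)\,dE\le C_p .
\end{equation}

We use three standard tools. The first is the theorem of Combes, Germinet and Klein \cite{CGK}. If an $N\times N$ matrix is the sum of a fixed symmetric matrix and a diagonal matrix whose entries are independent with densities bounded by a constant, then the number $\mathcal{N}_I$ of its eigenvalues in an interval $I$ satisfies
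\begin{equation}\label{cgk}
\ee\mathcal{N}_I(\mathcal{N}_I-1)\cdots(\mathcal{N}_I-k+1)\le(CN|I|)^k\qquad(k\ge1).
\end{equation}
This applies to $H_{m,\tau}$ after conditioning on everything but $\Phi_{m,0}$. It implies $\|\mathcal{N}_I\|_p\le C_p(1+N|I|)$. A dyadic decomposition then gives
\begin{equation}\label{Sbounds}
\|\im S(z)\|_p\le C_p,\qquad\|S(z)\|_p\le C_p\ln\left(2+1/\im z\right)
\end{equation}
whenever $\im z$ is at least a fixed multiple of $2^{-m}$. All spectral parameters in this section and in Section~\ref{metal} are of this kind.

The second tool is a shift. Write each entry of $\Phi_{m,0}$ as a sum of two independent standard Gaussians, and extract the average $w$ of the second summands. Then $H_{m,\tau}=H^\circ+w$, where $w$ has variance $2^{-m}$, is independent of $H^\circ$, and $H^\circ$ still obeys \eqref{cgk}. Differentiating the density of $w$ shows that $\nu_{m,\tau}$ has Lipschitz constant $C2^{m/2}$, and that for any functional $F$
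\begin{equation}\label{shift}
\left|\partial_E^k\,\ee F(H_{m,\tau}-E)\right|\le C\,2^{km/2}\,\|F(H_{m,\tau}-E)\|_2\qquad(k=1,2).
\end{equation}

The third tool is It\^o's formula for $\mathcal{G}=(H_{m,\tau}-z)^{-1}$, which reads
\begin{equation}\label{ito}
d\mathcal{G}=-\mathcal{G}\,d\Phi\,\mathcal{G}+\left(S\mathcal{G}^2+N^{-1}\mathcal{G}^3\right)d\tau .
\end{equation}
With primes denoting derivatives in $z$, its trace is
\begin{equation}\label{itoS}
dS=\left(SS'+\frac{S''}{2N}\right)d\tau+d\mathcal{M},\qquad d\langle\mathcal{M},\overline{\mathcal{M}}\rangle\le\frac{2\im S}{N^2(\im z)^3}\,d\tau .
\end{equation}

\begin{proposition}\label{dos}
There are probability densities $\nu_c$, uniformly bounded in the H\"older space $C^{1/3}(\rr)$, such that
\[
\sup_E|\nu_{m,\tau}(E)-\nu_c(E)|\le C2^{-2m/5},
\]
and $\nu_c\to\nu_0$ uniformly as $c\to0$. Moreover, there is a uniformly bounded function $M$ with $\im M=\pi\nu_c$ such that
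\begin{equation}\label{bias}
|\ee S_{m,\tau}(z)-M(E)|\le C2^{-2m/5}+Cm2^{m/2}|z-E| .
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{itoS}, $\partial_\tau\ee S=\frac12\partial_z\ee(S^2+S'/N)$. This is $\oh(m^22^{m/2})$ by \eqref{Sbounds} and \eqref{shift}. Hence
\[
|\ee S_{m,\tau}(z)-\ee S_{m-1}(z)|\le Cm^22^{m/2}t_m\le C2^{-2m/5}.
\]
The same two bounds give $|\partial_z\ee S|\le Cm2^{m/2}$. Therefore $M(E)=\lim_m\ee S_m(E+i2^{-m})$ exists and satisfies \eqref{bias}. Since $\nu_{m,\tau}$ is bounded and $C2^{m/2}$-Lipschitz, it differs from $\pi^{-1}\im\ee S_{m,\tau}(\cdot+i2^{-m})$ by $\oh(m2^{-m/2})$. This proves the uniform convergence, and \eqref{moments} shows that no mass is lost. Optimizing $m$ in
\[
|\nu_c(E)-\nu_c(E')|\le C2^{-2m/5}+C2^{m/2}|E-E'|
\]
gives the H\"older bound. Finally, for fixed $m$ the function $\ee S_m(E+i2^{-m})$ is continuous in $c$, uniformly in $E$, by the resolvent identity.
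\end{proof}

\section{Proof of the Insulating Scaling Laws}\label{insulator}
Let $c>0$, fix $n$, and let $K_m$ be the restriction of $H_n$ to $B_m$. For $m\ge1$ it has the law of $H_{m,\tau}$ with $\tau=\sum_{r=m}^n2^{m-r}t_r\le2t_m$. In this section $N=2^{m-1}$ is the size of half a block. The two diagonal blocks $A,A'$ of $K_m$ are independent copies of $K_{m-1}$, and the off-diagonal block is independent of them, with independent Gaussian entries.

We measure energies in units of $1/N$. Let $(a_i,\psi_i)$, $(a_j',\psi_j')$ and $(\lambda_k,\chi_k)$ be the eigenpairs of $NA$, $NA'$ and $NK_m$. We call the $a_i$ and $a_j'$ the \emph{levels}. In the basis $\{\psi_i,\psi_j'\}$, the off-diagonal block of $NK_m$ has independent centered Gaussian entries $V_{ij}$, independent of $A$ and $A'$, with variance
\begin{equation}\label{kappa}
\kappa^2=\kappa_m^2=\frac{J^22^{-cm}}{4}\sum_{l=0}^{n-m}2^{-(2+c)l}\in\left[\frac{J^22^{-cm}}{4},\frac{J^22^{-cm}}{3}\right].
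\end{equation}
The index $i$ always refers to $A$. Set $O_{ki}=\langle\chi_k,\psi_i\rangle$ and
\[
p_k=\sum_iO_{ki}^2,\quad p_k^*=\max_iO_{ki}^2,\quad\alpha_i=\sum_kO_{ki}^4,\quad\beta_i=\sum_kO_{ki}^2(p_k-O_{ki}^2).
\]
Thus $\alpha_i$ is the time-averaged probability of remaining in $\psi_i$, and $\beta_i$ is that of passing to another eigenvector of $A$. Note that
\begin{equation}\label{beta}
\sum_i\beta_i\le2\sum_k(p_k-p_k^*),\qquad\sum_kp_k(1-p_k)=\sum_i(1-\alpha_i-\beta_i).
\end{equation}
Both theorems rest on the following description of one step, whose error does not depend on $N$.

\begin{proposition}\label{onestep}
For $1\le m\le n$,
\[
\frac1N\ee\sum_i\left|\ee[\alpha_i\mid A]-1+\sqrt{2\pi}\,\kappa\,\nu_c(a_i/N)\right|+\frac1N\ee\sum_k(p_k-p_k^*)\le C\kappa^{11/10}.
\]
\end{proposition}

We first record some consequences of \eqref{cgk}. Partition $\rr$ into unit intervals $I$. Let $\mathcal{N}_I$ count the points $x$ of the combined family $\{a_i,a_j',\lambda_k\}$ in $I$, and let $Y_I=\sum_x(1+\operatorname{dist}(x,I))^{-3/2}$. All moments of $\mathcal{N}_I\le Y_I$ are bounded uniformly in $I$. The Cauchy-Schwarz inequality and \eqref{moments} therefore give
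\begin{equation}\label{palm}
\ee\sum_I\mathcal{N}_IY_I^p\le C_p\sum_I(\ee\mathcal{N}_I)^{1/2}\le C_pN .
\end{equation}
Let $\Gamma_1(z)=\sum_i(a_i-z)^{-1}$ and $\Gamma_2(z)=\sum_j(a_j'-z)^{-1}$, and let $\Gamma_3(z)$ be the trace of $(NK_m-z)^{-1}$ over the second half of $B_m$. By Plancherel's theorem, for $y\ge1$,
\[
\int|\Gamma_l(E+iy)|^2\,dE\le2\int(\im\Gamma_l(E+i))^2\,dE\le C\sum_I\mathcal{N}_IY_I ,
\]
so that
\begin{equation}\label{plancherel}
\ee\sum_I\min_{E\in I}|\Gamma_l(E+iy)|^2\le CN\qquad(l=1,2,3).
\end{equation}
This retains the cancellation between distant levels, which absolute values would turn into a factor $\ln N$. The next lemma shows that the cancellation survives the perturbation.

\begin{lemma}\label{gaplemma}
Let $D$ be real, diagonal and invertible, and let $\Pi$ and $\Pi'=1-\Pi$ be coordinate projections. Let $W$ be symmetric with $\Pi W\Pi=\Pi'W\Pi'=0$, and let the entries of $\Pi W\Pi'$ be independent centered Gaussians of variance $\kappa^2$. Suppose that $\|D^{-1}\|_\hs$, $|\tr\Pi D^{-1}|$ and $|\tr\Pi'D^{-1}|$ are at most $\Lambda$. Then, with probability at least $1-Ce^{-1/(C\kappa^2\Lambda^2)}$, the matrix $G=(D+W)^{-1}$ satisfies
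\[
\|G\|_\hs^2\le2\|D^{-1}\|_\hs^2,\qquad|\tr\Pi G|\le2\Lambda,\qquad|\tr\Pi'G|\le2\Lambda .
\]
\end{lemma}
\begin{proof}
We may assume that $\kappa\Lambda$ is small. Realize $W$ as a Brownian motion at time $\kappa^2$, and stop when one of the three bounds is attained. It\^o's formula gives $dG=-G\,dW\,G+G\mathcal{S}(G)G\,dt$, where
\[
\mathcal{S}(X)=\Pi\tr(\Pi'X)+\Pi'\tr(\Pi X)+\Pi X\Pi'+\Pi'X\Pi .
\]
Before the stopping time, $\|G\|+\|\mathcal{S}(G)\|\le C\Lambda$ and $\|\mathcal{S}(G^2)\|\le C\Lambda^2$. Hence the two partial traces have drift $\oh(\Lambda^3)$ and quadratic variation at rate $\oh(\Lambda^4)$. Put $h=\|D^{-1}\|_\hs^2$. The process $\tr G^2$ has drift $2\tr G^3\mathcal{S}(G)+\tr G^2\mathcal{S}(G^2)=\oh(\Lambda^2h)$ and quadratic variation at rate $\oh(\Lambda^2h^2)$. The exponential martingale inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{onestep}]
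We may assume that $\kappa$ is smaller than a constant depending on $J$. Set
\[
\delta=\kappa^{2/3},\qquad\Lambda=\kappa^{-3/4},\qquad\epsilon=\kappa^{6/5},\qquad L=\kappa^{-1/100}.
\]

\emph{Step 1: regular levels.} Call $i$ regular if the following hold:
\begin{enumerate}
\item $|a_i|\le NL$;
\item at most two levels, including $a_i$, lie within $6\delta$ of $a_i$;
\item the unit interval $I\ni a_i$ has $Y_I\le L$ and $\min_{E\in I}|\Gamma_l(E+i)|\le\Lambda/2$ for $l=1,2$.
\end{enumerate}
We bound the failures of these conditions using \eqref{moments}, then \eqref{cgk} with $k=3$ on a cover by intervals of length $\oh(\delta)$, and then \eqref{palm} and \eqref{plancherel}. The expected number of irregular $i$ is at most $CN(\kappa^2+L\delta^2+L\Lambda^{-2})$.

\emph{Step 2: approximate eigenvectors.} Let $i$ be regular. Let $U$ be the set of levels within $\delta$ of $a_i$, and let $F$ be the set of all other levels. If $U$ contains no level of $A'$, put $\mathcal{V}_i=\{\psi_i\}$. Otherwise $U=\{a_i,a_j'\}$, and we let $\mathcal{V}_i$ consist of the two normalized eigenvectors of
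\[
\begin{pmatrix}a_i&V_{ij}\\V_{ij}&a_j'\end{pmatrix}
\]
in the span of $\psi_i$ and $\psi_j'$. In this case we discard $i$ if $|V_{ij}|>\delta$.

Each $e\in\mathcal{V}_i$ is an eigenvector of the $U$-block of $NK_m$. Its eigenvalue $\mu$ satisfies $|\mu-a_i|\le2\delta$, and $|x-\mu|\ge|x-a_i|/2$ for $x\in F$. Regularity gives
\[
h_i:=\sum_{x\in F}|x-a_i|^{-2}\le CL\delta^{-2}\le\Lambda^2/4 .
\]
The sum of $(x-\mu)^{-1}$ over the levels of $A$ in $F$ differs from $\Gamma_1(E+i)$ by $\oh(L/\delta)$ for every $E\in I$. It is therefore at most $\Lambda$ in modulus, and the same holds for $A'$. Thus Lemma~\ref{gaplemma} applies to the $F$-block of $NK_m-\mu$. We call its inverse $G$ and discard $i$ if the conclusion of the lemma fails.

Let $W$ be the $F\times U$ block of $NK_m$, which is independent of $G$ and $e$ given $A,A'$. The vector $u=e-GWe$ satisfies
\[
(NK_m-\mu)u=-W^TGWe .
\]
The at most four entries of $W^TGW$ are Gaussian quadratic forms with mean $\oh(\kappa^2\Lambda)$ and variance $\oh(\kappa^4\Lambda^2)$. Their moments show that $\|W^TGW\|\le\epsilon$ except with probability $\oh(\kappa^2)$. If this fails, we again discard $i$. The regular indices which remain are called good. The expected number of discarded indices is $\oh(N\kappa^2)$.

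Put $\theta_e=\|GWe\|$. The mean of $\theta_e^2$ over $W$ is at most $\kappa^2\|G\|_\hs^2\le8\kappa^2h_i$. By \eqref{cgk}, for every $\omega>0$ the expected number of pairs of levels at distance at most $\omega$, one of them in $[-NL,NL]$, is $\oh(NL\omega)$. Summing over dyadic $\omega\ge\delta$ gives
\[
\ee\sum_{i\text{ good}}\sum_{e\in\mathcal{V}_i}\theta_e^2\le CNL\kappa^2/\delta .
\]

\emph{Step 3: exact eigenvectors.} For good $i$ and $e\in\mathcal{V}_i$, let $\lambda_{k(e)}$ be the eigenvalue closest to $\mu$. Let $\Delta_k$ denote the distance from $\lambda_k$ to the rest of the spectrum. Since $\hat u=u/\|u\|$ has residual at most $\epsilon$,
\begin{equation}\label{quasi}
|\lambda_{k(e)}-\mu|\le\epsilon,\qquad1-\langle\hat u,\chi_{k(e)}\rangle^2\le4\epsilon^2/\Delta_{k(e)}^2 .
\end{equation}
In particular $|\lambda_{k(e)}-a_i|\le3\delta$, so by regularity each $k$ arises from at most four pairs $(i,e)$. Define
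\[
\err_i=\sum_{e\in\mathcal{V}_i}\left(\theta_e^2+\min\{1,\epsilon/\Delta_{k(e)}\}\right)
\]
for good $i$, and $\err_i=1$ otherwise. For $\omega\le1$, the bound \eqref{cgk} for $K_m$ shows that on average $\oh(NL\omega)$ eigenvalues in $[-2NL,2NL]$ have $\Delta_k\le\omega$. Collecting the estimates,
\begin{equation}\label{errsum}
\frac1N\ee\sum_i\err_i\le CL\left(\delta^2+\Lambda^{-2}+\kappa^2/\delta+\epsilon\ln(1/\epsilon)\right)\le C\kappa^{11/10}.
\end{equation}

Consider the indices with $\err_i\le1/100$. For these, \eqref{quasi} places $\chi_{k(e)}$ within distance $1/2$ of $\pm e$. All the vectors $e$ involved are mutually orthogonal, because two regular levels cannot share a partner $a_j'$. Hence the indices $k(e)$ are distinct. Also $\langle\hat u,\psi_i\rangle^2=\langle e,\psi_i\rangle^2/(1+\theta_e^2)$, so
\[
O_{k(e),i}^2=\langle e,\psi_i\rangle^2+\oh(\err_i),\qquad\sum_{e\in\mathcal{V}_i}\langle e,\psi_i\rangle^2=1 .
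\]
It follows that $\sum_kp_k^*\ge N-C\sum_i\err_i$. Since $\sum_kp_k=N$, this bounds the second term in the proposition.

For the same indices, $\alpha_i=\sum_e\langle e,\psi_i\rangle^4+\oh(\err_i)$. Diagonalizing the $2\times2$ matrix shows that the sum equals $1-w_i$, where
\[
w_i=\sum_{j:\,|a_j'-a_i|\le\delta}\frac{2V_{ij}^2}{(a_j'-a_i)^2+4V_{ij}^2}.
\]
If $n_i$ is the number of terms in this sum, then for every $i$
\[
|\alpha_i-1+w_i|\le C\err_i+n_i(n_i-1),
\]
and $\ee n_i(n_i-1)\le C\delta^2$ by independence and \eqref{cgk}. By Proposition~\ref{dos}, the levels $a_j'$ have intensity $\nu_c(a_i/N)+\oh(\kappa)$ within $\delta$ of $a_i$. Since
\[
\int_\rr\frac{2V^2}{x^2+4V^2}\,dx=\pi|V|,\qquad\ee|V_{ij}|=\sqrt{2/\pi}\,\kappa ,
\]
we obtain $\ee[w_i\mid A]=\sqrt{2\pi}\,\kappa\,\nu_c(a_i/N)+\oh(\kappa^2/\delta)$. Together with \eqref{errsum}, this bounds the first term.
\end{proof}

In the next two proofs we use that the law of $V$ is invariant under changing the signs of its rows and columns. Consequently, given $A$ and $A'$, we may multiply each column $(O_{ki})_k$ by an independent random sign without changing the joint law of $O$ and the $\lambda_k$. The same holds for the overlaps with the $\psi_j'$.

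\begin{proof}[Proof of Theorem~\ref{gumbelthm}]
Since $|P_n(R,f)|\le\int|f|\,\nu_{n,t_n}$, the bounds \eqref{moments} and \eqref{cgk} allow us to assume $f\in C^{1/3}$. For $R\le m\le n$, let
\[
\mathcal{I}_m(f)=2^{-R}\,\ee\sum_kf(\lambda_k/N)\,\|1_{B_R}\chi_k\|^4 .
\]
The symmetry of the tree gives $\mathcal{I}_n(f)=P_n(R,f)$, and $\mathcal{I}_R(f)=\int f\nu_c+\oh(2^{-R/5})$ by Proposition~\ref{dos} and \eqref{moments}.

Let $m>R$, and put $q_{il}=\langle\psi_i,1_{B_R}\psi_l\rangle$ and $x_i=q_{ii}\le1$. Then $\|1_{B_R}\chi_k\|^2=\sum_{i,l}O_{ki}O_{kl}q_{il}$. The average of its square over the signs is
\[
\sum_iO_{ki}^4x_i^2+\sum_{i\ne l}O_{ki}^2O_{kl}^2\left(x_ix_l+2q_{il}^2\right).
\]
As $q_{il}^2\le x_ix_l\le x_i$, the second sum contributes at most $3\sum_ix_i\beta_i$ after summation over $k$. In the first sum we replace $f(\lambda_k/N)$ by $f(a_i/N)$. Because $\sum_kO_{ki}^2(\lambda_k-a_i)^2=\sum_jV_{ij}^2$ has mean $N\kappa^2$, the conditional mean error for each $i$ is $\oh(x_i2^{-m/6})=\oh(x_i\kappa^{11/10})$.

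Now suppose $Z_i$ depends only on the levels and on $V$. Averaging over the $N2^{-R}$ balls of radius $R$ in the first half, which are equivalent under the symmetry of the tree, gives
\[
2^{-R}\,\ee\sum_ix_iZ_i=N^{-1}\ee\sum_iZ_i .
\]
Hence Proposition~\ref{onestep} and \eqref{beta} yield
\[
\left|\mathcal{I}_m(f)-\mathcal{I}_{m-1}\left(f\,(1-\sqrt{2\pi}\,\kappa_m\nu_c)\right)\right|\le C\|f\|_{C^{1/3}}\,\kappa_m^{11/10}.
\]
For our choice of $R$, formula \eqref{kappa} gives $\max_{m>R}\kappa_m=\oh(c)$ and
\[
\lim_{c\downarrow0}\lim_{n\to\infty}\sum_{m=R+1}^n\kappa_m=\frac{J}{\sqrt3}\,\frac{2}{\ln2}\,e^{-s}.
\]
The functions $f\prod_{r>m}(1-\sqrt{2\pi}\,\kappa_r\nu_c)$ are therefore bounded in $C^{1/3}$. Iterating from $m=n$ down to $R+1$, we get
\[
P_n(R,f)=\int f\,\nu_c\prod_{m=R+1}^n\left(1-\sqrt{2\pi}\,\kappa_m\nu_c\right)dE+\oh(c^{1/10}).
\]
The theorem follows since $\nu_c\to\nu_0$ uniformly.
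\end{proof}

\begin{proof}[Proof of Theorem~\ref{volumethm}]
For a nonnegative vector $y$ write $\ent(y)=-\sum y\ln y$. Let $e_m$ be the mean of $\ent(\chi_k^2)$ over $k$ and the randomness, so that $e_0=0$ and $e_n=\mathcal{E}_n$.

\emph{Lower bound.} Fix $k$ and a site $x$ in the first half. Put $y_i=O_{ki}^2\psi_i(x)^2$ and $y=\sum_iy_i$, and let $i^*$ attain $p_k^*$. Over the random signs, $X=\chi_k(x)^2$ has mean $y$ and variance $2\sum_{i\ne l}y_iy_l\le4y(y-y_{i^*})$. From $\ln(X/y)\le X/y-1$ we see that the mean of $X\ln X$ is at most $y\ln y+4(y-y_{i^*})$. We sum over $x$ and use the concavity of $\ent$. The first half then contributes to the sign average of $\ent(\chi_k^2)$ at least
\[
-p_k\ln p_k+\sum_iO_{ki}^2\ent(\psi_i^2)-4(p_k-p_k^*).
\]
The second half is treated in the same way. Since $\sum_kO_{ki}^2=1$ and $-p\ln p-(1-p)\ln(1-p)\ge p(1-p)$,
\[
e_m-e_{m-1}\ge\frac{1}{2N}\ee\sum_k\left(p_k(1-p_k)-8(p_k-p_k^*)\right)\ge\sqrt{\frac\pi2}\,\kappa_m\int\nu_c^2\,dE-C\kappa_m^{11/10}.
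\]
The last step uses \eqref{beta} and Propositions~\ref{dos} and~\ref{onestep}. By \eqref{moments}, $\int\nu_c^2$ is bounded below. Thus there is a constant $C_1$ such that $e_m-e_{m-1}\ge\kappa_m/C$ for all $m\ge C_1/c$. Summing over $C_1/c\le m\le(C_1+1)/c$ proves the lower bound.

\emph{Upper bound.} Apply Jensen's inequality to the signs. The entropy of a mixture is at most the mean entropy of its components plus the entropy of the weights, so
\[
e_m-e_{m-1}\le\frac1N\ee\sum_i\ent\left((O_{ki}^2)_k\right).
\]
We have $w\ln(1/w)\le C(w(1-w))^{1/2}w^{3/8}$ on $[0,1]$, and $N^{-1}\ee\sum_i(1-\alpha_i)\le C\kappa_m$ by Proposition~\ref{onestep}. The Cauchy-Schwarz inequality therefore gives
\begin{equation}\label{entup}
e_m-e_{m-1}\le C\kappa_m^{1/2}\Big(\frac1N\ee\sum_{i,k}|O_{ki}|^{3/2}\Big)^{1/2}.
\end{equation}
With $d_{ki}=1+|\lambda_k-a_i|$, Young's inequality gives $|O_{ki}|^{3/2}\le O_{ki}^2d_{ki}^{1/2}+d_{ki}^{-3/2}$. The second terms have total mean $\oh(N)$ by \eqref{palm}.

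For the first terms, let $y\ge1$ and $G=(NK_m-a_i-iy)^{-1}$, written in the basis $\{\psi_i,\psi_j'\}$. Then
\[
T_i(y):=\sum_kO_{ki}^2\frac{(\lambda_k-a_i)^2}{(\lambda_k-a_i)^2+y^2}=\re(1+iyG_{ii})=\re\sum_jV_{ij}G_{ji}.
\]
Gaussian integration by parts yields
\[
\ee T_i(y)=-\kappa^2\re\ee\sum_j(G_{jj}G_{ii}+G_{ji}^2)\le\frac{\kappa^2}{y}\,\ee\left(|\Gamma_3(a_i+iy)|+1\right).
\]
The function $\Gamma_3(\cdot+iy)$ varies by at most $CY_I$ on $I$. Hence \eqref{palm}, \eqref{plancherel} and the Cauchy-Schwarz inequality give $\ee\sum_iT_i(y)\le CN/y$. Since
\[
\sum_kO_{ki}^2d_{ki}^{1/2}\le C+C\int_1^\infty T_i(y)\,y^{-1/2}\,dy,
\]
the bracket in \eqref{entup} is bounded. We conclude that $\mathcal{E}_n\le C\sum_m2^{-cm/4}\le C/c$.
\end{proof}

\section{Proof of the Metallic Scaling Laws}\label{metal}
Fix $E$ with $\nu_0(E)>0$, on which constants may now depend. Let $c=-\gamma<0$ be so close to zero that $a=\pi\nu_c(E)\ge\pi\nu_0(E)/2$. We return to $N=2^m$ and set
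\[
M=M(E),\qquad g_m=2^mt_m=J^22^{\gamma m},\qquad T_m=\sum_{r>m}t_r\asymp t_m .
\]
Here $\im M=a$, and $g_0$ is understood as $J^2$. We will follow the Green function along the deterministic characteristic $E+M(T_{m-1}-\tau)$. This requires fluctuations of $S$ much smaller than the size $g_m^{-1/2}$ which independent levels would produce. They are controlled by a convex functional whose dissipation is an instance of the inequality of C\'ordoba and C\'ordoba \cite{CC}.

\begin{lemma}\label{rigidity}
Fix $C_1<\infty$. If $0\le\tau\le t_m$, $\im z\ge\frac a2(T_{m-1}-\tau)$ and $|z-E|\le C_12^{-3m/5}$, then
\[
\|S_{m,\tau}(z)-M\|_2\le C/g_m .
\]
\end{lemma}
\begin{proof}
Since $\gamma\le1/25$, every term of order $m^22^{-m/10}$ is $\oh(g_m^{-2})$. Write $b=\im S$.

\emph{Step 1: the imaginary part on a path.} Define $F$ on $[0,\infty)$ by $F(a)=F'(a)=0$ and $F''=1_{(a/2,\infty)}$. Then
\begin{equation}\label{Fcomp}
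\tfrac38(x-a)^2\le F(x)\le\tfrac12(x-a)^2 .
\end{equation}
The function $\Psi(x)=(x-a/2)F'(x)-F(x)$ is nondecreasing, so it has a convex antiderivative $\Theta$.

Evaluate $b$ at $E+iy$ with $y=\frac a2(T_{m-1}-\tau)$. We have $\im(SS')=\partial_E(b\re S)$ and $\partial_E\re S=\partial_yb$. By \eqref{itoS}, the drift of $F(b)$ is therefore at most
\[
\partial_E\left(F(b)\re S\right)+\Psi(b)\,\partial_yb+\frac{1}{2N}\partial_E^2F(b)+\frac{b}{N^2y^3}.
\]
By \eqref{Sbounds} and \eqref{shift}, the first and third terms have mean $\oh(m2^{m/2})$. The second has mean $\partial_y\varphi$, where $\varphi(E,y)=\ee\Theta(b(E+iy))$. If $P_h$ is the Poisson kernel, Jensen's inequality gives $\varphi(\cdot,y+h)\le P_h*\varphi(\cdot,y)$. Since $|\varphi|\le C$ and $|\partial_E^2\varphi|\le C2^m$, this implies $\partial_y\varphi\le C2^{m/2}$. Over the interval $0\le\tau\le t_m$, the quantity $\ee F(b)$ can thus increase by at most
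\[
Ct_m\left(m2^{m/2}+N^{-2}t_m^{-3}\right)\le Cg_m^{-2}.
\]

Let $f_m$ be the value of $\ee F(b)$ at $\tau=t_m$. At $\tau=0$, $b$ is the average of two independent copies $b_1,b_2$ of the final value of the preceding step. By \eqref{Fcomp} and \eqref{bias},
\[
\ee F\Big(\frac{b_1+b_2}{2}\Big)\le\frac14\ee(b_1-a)^2+\frac14(\ee b_1-a)^2\le\frac23f_{m-1}+Cg_m^{-2}.
\]
Hence $f_m\le\frac23f_{m-1}+Cg_m^{-2}$. As $\frac23\,4^\gamma<1$, we obtain $\ee(b-a)^2\le Cg_m^{-2}$ along the whole path.

\emph{Step 2: the imaginary part at $z$.} For $y$ as above, the function $x\mapsto\ee(b(x+iy)-a)^2$ is bounded and $C2^{m/2}$-Lipschitz by \eqref{shift}. Representing $b(z)$ as a Poisson integral over the line at height $y$ gives
\[
\ee(b(z)-a)^2\le Cg_m^{-2}+Cm2^{-m/10}.
\]

\emph{Step 3: the real part.} We have $\ee|S-M|^2=\re\phi+2\,\ee(b-a)^2$ with $\phi=\ee(S-M)^2$. The function $\phi$ is holomorphic, and $|\phi'|\le Cm^22^{m/2}$ by \eqref{shift}. It therefore suffices to bound $\|S(\zeta)-M\|_2$ at $\zeta=E+i2^{-3m/5}$, and we may assume that $m$ is large.

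Let $k=\lceil4m/5\rceil$. Applying \eqref{itoS} and \eqref{Sbounds} at the fixed point $\zeta$, in the steps $k+1,\dots,m$, shows that $S(\zeta)$ is within $\oh(m2^{-m/10})$ in $L^2$ of the average of $2^{m-k}$ independent copies of $S_k(\zeta)$. This average has variance $\oh(m^22^{-m/5})$, and its mean is $M+\oh(m2^{-m/5})$ by \eqref{bias}. Hence $|\phi(z)|\le Cm^22^{-m/10}$.
\end{proof}

For $\eta\ge0$, consider in the $m$-th step the spectral parameter
\[
z=E+i\eta+M(T_{m-1}-\tau),\qquad0\le\tau\le t_m,
\]
and set
\[
G=\langle\delta_1,(H_{m,\tau}-z)^{-1}\delta_1\rangle,\qquad y=\im z,\qquad u=\im G,\qquad\omega_j=\frac{y^j\,\partial_z^jG}{u}.
\]
The end of one step agrees with the beginning of the next, and $|\omega_j|\le j!$ by the spectral theorem. Let $u_m^\eta$ be the value of $u$ at the end of step $m$, and let $u_0^\eta$ be its initial value.

With $v=(H_{m,\tau}-z)^{-1}\delta_1$, equation \eqref{ito} becomes
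\begin{equation}\label{itoG}
dG=-v^Td\Phi\,v+\left((S-M)G'+\frac{G''}{2N}\right)d\tau .
\end{equation}
Since $\|v\|^2=u/y$ and $v^Tv=G'$, the quadratic variation of $u$ has rate $N^{-1}(u^2/y^2-\re G'^2)$. Consequently
\begin{equation}\label{logu}
d\ln u=d\mathcal{L}+\left(-\frac{1-\re\omega_1^2}{2Ny^2}+\frac{\im\omega_2}{2Ny^2}+\frac{\im\left((S-M)\omega_1\right)}{y}\right)d\tau,
\end{equation}
where $\mathcal{L}$ is a continuous martingale with
\[
d\langle\mathcal{L}\rangle=\frac{1-\re\omega_1^2}{Ny^2}\,d\tau .
\]

\begin{lemma}\label{flat}
If $0\le\eta\le T_{m-1}$, then $\|\omega_1\|_2+\|\omega_2\|_2\le Cg_m^{-1/2}$ throughout step $m$.
\end{lemma}
\begin{proof}
In each step $r\le m$ we have $y\asymp t_r$. Lemma~\ref{rigidity} and Cauchy's estimate on a circle of radius $y/4$ show that
\[
D=\sum_{l=0}^2y^l\left|\partial_z^l(S-M)\right|
\]
satisfies $\|D\|_2\le C/g_r$. Differentiate \eqref{itoG} in $z$, and use $|\partial_z^lG|\le l!\,u/y^l$ and $\|\partial_z^lv\|\le l!\,\|v\|/y^l$. It\^o's formula then shows, for $j=1,2$, that the quotient $\partial_z^jG/u$ has drift and rate of quadratic variation bounded by
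\[
Cy^{-j}\left(\frac Dy+\frac{1}{2^ry^2}\right)\qquad\text{and}\qquad\frac{Cy^{-2j}}{2^ry^2},
\]
respectively. Its increment during step $r$ is therefore $\oh(t_r^{-j}g_r^{-1/2})$ in $L^2$. These bounds grow geometrically in $r$, and the initial value is bounded. Summing over $r\le m$ and multiplying by $y^j\asymp t_m^j$ proves the claim.
\end{proof}

We now take $\eta=0$ and abbreviate $u_m=u_m^0$. With $q=2^{\gamma-1}$,
\begin{equation}\label{vm}
v_m:=\int_0^{t_m}\frac{d\tau}{Ny^2}=\frac{(1-q)^2}{q\,a^2g_m}.
\end{equation}
Inserting Lemmas~\ref{rigidity} and~\ref{flat} into \eqref{logu} gives
\begin{equation}\label{walk}
\ln u_m-\ln u_{m-1}=\mathcal{L}_m-\frac{v_m}{2}+\epsilon_m,\qquad\|\epsilon_m\|_1+\|\langle\mathcal{L}\rangle_m-v_m\|_1\le Cg_m^{-3/2}.
\end{equation}
Here $\mathcal{L}_m$ and $\langle\mathcal{L}\rangle_m\le2v_m$ are the increments of $\mathcal{L}$ and of its quadratic variation in step $m$. It remains to relate $u_m$ to the infinite-volume quantity.

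\begin{lemma}\label{compare}
If $k\ge1$ and $T_k<\eta\le T_{k-1}$, then $\|\ln(\pi\rho_\eta(E))-\ln u_k\|_1\le Cg_k^{-1/2}$.
\end{lemma}
\begin{proof}
Since $\partial_\eta\ln u_k^\eta=\re\omega_1/y$, Lemma~\ref{flat} gives $\|\ln u_k^\eta-\ln u_k\|_1\le Cg_k^{-1/2}$. In a step $m>k$ we have $y\ge\eta$, so \eqref{logu} yields
\[
\|\ln u_m^\eta-\ln u_{m-1}^\eta\|_1\le C\left(\frac{t_m}{2^m\eta^2}\right)^{1/2}+\frac{Ct_m}{2^m\eta^2}+\frac{t_m}{\eta}\sup_\tau\|S-M\|_1 .
\]
The first two terms sum to $\oh(g_k^{-1/2})$. For $m\le3k/2$ we have $|z-E|\le C\eta\le C2^{-3m/5}$. Lemma~\ref{rigidity} then applies, and the last terms sum to $\oh(g_k^{-1})$. For $m>3k/2$ we use $\|S-M\|_1\le Ck$ from \eqref{Sbounds}, and they sum to $\oh(k2^{-2k/5})$. Finally, $u_m^\eta\to\pi\rho_\eta(E)$ almost surely, and Fatou's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{orderthm}]
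By \eqref{vm} and \eqref{walk}, $\ln u_m$ converges in $L^1$. By Lemma~\ref{compare}, $\ln(\pi\rho_\eta(E))$ has the same limit as $\eta\downarrow0$, and we call it $\ln(\pi\rho(E))$. For every $k\ge0$,
\[
\ee\ln(\pi\rho(E))=\ee\ln u_k-\sum_{m>k}\left(\frac{v_m}{2}+\oh(g_m^{-3/2})\right).
\]
Taking $k=0$ and using $|\ee\ln u_0|\le C$ and $\sum_mg_m^{-1}\le C/\gamma$ gives $-\ee\ln\rho(E)\le C/\gamma$.

For the opposite bound, fix a constant $K>J^2$ so large that each summand is at least $v_m/4$ whenever $g_m\ge K$. Let $k$ be the first index with $g_k\ge K$. Then the sum is at least $1/(CK\gamma)$. On the other hand, $\ee\ln u_k\le\ln\ee u_k\le C$ by \eqref{Sbounds}, since all sites are equivalent. This proves the theorem for small $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lognormalthm}]
Choose $k$ with $T_k<\eta\le T_{k-1}$. Then $2^{-(1-\gamma)k}\asymp\eta=(\gamma e^{-s})^{1/\gamma}$, so
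\[
g_k=(1+o(1))\,J^2e^s/\gamma\qquad\text{as }\gamma\to0 .
\]
By \eqref{vm} and Proposition~\ref{dos},
\[
\sum_{m>k}v_m=\frac{1+o(1)}{2a^2\,g_k\,\gamma\ln2}\longrightarrow\sigma^2,\qquad\sum_{m>k}g_m^{-3/2}=\oh(\gamma^{1/2}).
\]
Lemma~\ref{compare} and \eqref{walk} now give
\[
\ln\frac{\rho(E)}{\rho_\eta(E)}=\sum_{m>k}\mathcal{L}_m-\frac{\sigma^2}{2}+o(1)\qquad\text{in }L^1 .
\]
The sum is the terminal value of a continuous martingale whose total quadratic variation tends to $\sigma^2$ in $L^1$. Representing it as a time-changed Brownian motion shows that it converges in distribution to a centered Gaussian of variance $\sigma^2$.
\end{proof}

\end{document}
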